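\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,esint}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\G}{\mathbb G}
\newcommand{\g}{\mathfrak g}
\newcommand{\rr}{\mathbb R}
\newcommand{\bb}{\mathbf b}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\mm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sg}{sg}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
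\numberwithin{equation}{section}
\title[Contact velocities of bounded deformation]{Transport and flow for contact velocities of bounded deformation in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove well-posedness for the transport and flow equations on an arbitrary Carnot group, for contact velocities whose symmetric horizontal gradient is only a measure. This extends Ambrosio's $BV$ theorem to all Carnot groups and to the larger class of fields of bounded deformation. The result is quantitative: flows are stable at a rate $|\log\eps|^{-\alpha}$, and mixing to scale $\eps$ costs at least $c|\log\eps|^{\alpha}$. If the group has no abelian factor, as is the case for Heisenberg groups, uniqueness and stability of regular Lagrangian flows require no assumption on the divergence. The proof is Lagrangian and uses no commutator estimate.
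\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the \emph{transport equation}
\begin{equation}\label{transport}
\begin{cases}
\partial_\tau u+\langle\bb,\nabla u\rangle+cu=0&\text{in }(0,\bar\tau)\times\G\\
u(0,\cdot)=u_0&\text{in }\G
\end{cases}
\end{equation}
and the \emph{flow equation}
\begin{equation}\label{flow}
\begin{cases}
\dot\Phi(\tau,p)=\bb(\tau,\Phi(\tau,p))&\text{in }(0,\bar\tau)\times\G\\
\Phi(0,p)=p&\text{in }\G
\end{cases}
\end{equation}
on a Carnot group $\G$ of arbitrary step $s$. We ask two things of the velocity $\bb$:
\begin{itemize}
\item[(i)] it is a \emph{contact} vector field in the sense of distributions;
\item[(ii)] it has \emph{bounded deformation}: the symmetric part $E\bb$ of the horizontal gradient of its horizontal component is a measure, whose local mass is integrable in time.
\end{itemize}
The tensor $E\bb$ is the rate at which $\bb$ stretches horizontal lengths. We show that its total mass controls the separation of trajectories, with an explicit modulus.

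\medskip
In Euclidean spaces, well-posedness is due to DiPerna and Lions \cite{DL} for Sobolev fields and to Ambrosio \cite{A} for $BV$ fields. Bianchini and Bonicatto \cite{BB} replaced the bound on the divergence by near incompressibility. For fields of bounded deformation, the results in the literature known to us require the symmetric gradient to be integrable \cite{CP} or to have no Cantor part \cite{ACM}. On the quantitative side, Crippa and De Lellis \cite{CDL} proved logarithmic stability and exponential bounds on mixing for $W^{1,p}$ fields with $p>1$. Bressan \cite{Br} had conjectured the exponential bound for $p=1$, and this was recently disproved by Bou-Rabee and Cooperman \cite{BRC}. The lower bound on the mixing scale available for general $BV$ fields, due to Huysmans and Said \cite{HS}, involves a tower of exponentials.

\medskip
Ambrosio and Trevisan \cite{AT} developed a theory on metric measure spaces which is based on bounds for the deformation. As observed by Ambrosio, Somma, Verzellesi and Vittone \cite{ASVV}, it does not reach contact fields, because these are not horizontal. Contact fields with horizontal Sobolev regularity were treated by commutator estimates in \cite{ASVV} for Heisenberg groups, and by Somma, Verzellesi and Vittone \cite{SVV} for all Carnot groups. These results are qualitative and need the whole horizontal gradient to be integrable. The paper \cite{SVV} is our starting point.

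\medskip
Our main result is Theorem \ref{main}. Let $\eta$ be a finite measure on integral curves of $\bb$ which stay well inside a bounded open set $\Omega$, and suppose that its time marginals have density at most $L$. Let $d$ be the Carnot-Carath\'eodory distance. Given $0<\eps<\varrho\le1$ and a time $\tau_0$, we find a set $Z$ of curves with
\begin{equation}\label{intro1}
\eta(Z)\le \frac{C}{\log^\alpha(\varrho/\eps)}\left((1+D)\|\eta\|+L\int_0^{\bar\tau}|E\bb_\tau|(\Omega)\,d\tau\right)
\end{equation}
such that any two curves $\gamma,\gamma'\notin Z$ satisfy
\begin{equation}\label{intro2}
d(\gamma(\tau_0),\gamma'(\tau_0))\ge\varrho\quad\Longrightarrow\quad d(\gamma(\tau),\gamma'(\tau))>\eps\quad\text{for every }\tau.
\end{equation}
Here $C$ and $\alpha>0$ depend only on $\G$. If $\G$ has an abelian factor, then $D=\int_0^{\bar\tau}\|\divv\bb_\tau\|_{L^\infty(\Omega)}\,d\tau$. \emph{In every other Carnot group $D=0$}, and nothing is assumed about the divergence. The estimate also holds for approximate integral curves. It has the following consequences.
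\begin{itemize}
\item Under the growth and divergence bounds of \cite{SVV}, \eqref{flow} has a unique regular Lagrangian flow, and \eqref{transport} has a unique bounded solution, which is renormalized. In particular, this covers contact fields with horizontal $BV$ regularity.
\item An $L^1$ perturbation of $\bb$ of size $\eps^s$ moves the flow by less than $\sqrt\eps$, outside a set of measure $O(|\log\eps|^{-\alpha})$. Mixing to scale $\eps$ requires a total deformation of order at least $|\log\eps|^\alpha$.
\item On groups without abelian factor, regular Lagrangian flows are unique, stable and compact with no bound on the divergence and no lower bound on the density.
\end{itemize}
The exponent $\alpha$ produced by the proof is small, and we do not determine the best one.

\medskip
The idea is as follows. Color some trajectories red and some blue, the two colors being far apart at time $\tau_0$. By a minimization over subfamilies of red trajectories and the pigeonhole principle, we find two widely separated scales with this property: almost all the deformation near the red particles at the large scale is already near them at the small scale. Thus a ball which is centered at a blue particle and reaches up to the nearest red one moves almost rigidly. At the same scales, $E\bb$ can be assumed to have an almost constant direction at each fixed time. We prove that a field with these two properties cannot push particles into the ball. No regularity of the direction in time is needed.

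\medskip
Several ingredients have antecedents. Freezing the direction of the derivative goes back to \cite{A}. Selecting a scale at which the mass of the mollified derivative barely changes is taken from \cite{HS}. The study of $BD$ functions along lines is classical \cite{ACD}, and monotonicity along horizontal lines is central in \cite{CKN}. Deducing uniqueness from the disjointness of trajectories follows \cite{BB}, and the passage from a priori estimates to existence and compactness of flows follows \cite{CDL}.

\medskip
Section \ref{sec2} fixes the notation. In Section \ref{sec3} we introduce contact fields of bounded deformation, express their divergence in terms of $E\bb$, and prove a Poincar\'e-Korn inequality. Section \ref{sec4} contains the local estimate. Its geometric content is that the horizontal velocity $a$ at the boundary of a rigid region with horizontal normal $\nu$ approximately satisfies
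\[
\langle a,\nu\rangle\,[a,e]=0\qquad\text{for every horizontal }e.
\]
In other words, a contact field can form a compressive shock only in a central direction. This is why the divergence matters only in the presence of an abelian factor. In Section \ref{sec5} we prove \eqref{intro1} and \eqref{intro2}. Well-posedness, stability and the bound on mixing are derived in Section \ref{sec6}.

\section{Preliminaries}\label{sec2}
\subsection{Main notation}
We fix $\bar\tau\in(0,\infty)$. Unless otherwise stated, $C$ and $c$ in estimates denote positive constants which depend only on $\G$ and its metric, and may change from line to line. Lebesgue measure is denoted by $\LL^n$ or $|\cdot|$. Matrices carry the Hilbert-Schmidt norm.

\subsection{Carnot groups}
We refer to \cite{FS} for the facts recalled here. Through the exponential map we identify $\G$ with its stratified Lie algebra $\g=V_1\oplus\dots\oplus V_s\simeq\rr^n$. A scalar product on $V_1$ is given. The maps
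\[
\pi_i:V_1^{\otimes i}\to V_i,\qquad\pi_i(e_1\otimes\dots\otimes e_i)=[e_1,[e_2,\dots,[e_{i-1},e_i]\dots]]
\]
are onto. We extend the scalar product to $\g$ by making the layers orthogonal and each $\pi_i$ isometric on $(\ker\pi_i)^\perp$. For $\xi\in\g$, we write $X_\xi$ and $X_\xi^r$ for the corresponding left and right-invariant fields.

The dilation $\delta_r$ is multiplication by $r^i$ on $V_i$, and $Q=\sum_ii\dim V_i$. Lebesgue measure is bi-invariant. We write $B(p,r)$ for the open balls of $d$ and set $B_r=B(0,r)$, so that $|B(p,r)|=r^Q|B_1|$. Lebesgue points are defined by means of these balls. We have $d(p,p\cdot e)=|e|$ for $e\in V_1$, and on each bounded set
\begin{equation}\label{ballbox}
c|p-q|\le d(p,q)\le C|p-q|^{1/s},
\end{equation}
with constants depending on the set. We say that $\G$ has an \emph{abelian factor} if $V_1$ contains a nonzero central vector. Equivalently, $\G=\rr\times\G'$ for a possibly trivial Carnot group $\G'$.

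\subsection{Isometries}
Let $O$ be an automorphism of $\G$ which preserves $V_1$ and its norm. Then $O$ commutes with dilations, and it is orthogonal on $\g$ by our choice of scalar product. We denote by $\KK$ the finite-dimensional space of infinitesimal generators of the group of maps $z\mapsto p\cdot Oz$. Every $k\in\KK$ is the sum of a right-invariant field and a linear field tangent to the Euclidean spheres centered at $0$. We fix a norm $\|\cdot\|$ on $\KK$.

\begin{theorem}[Le Donne-Ottazzi \cite{LO}]\label{isometries}
Every isometry between open subsets of $(\G,d)$ is the restriction of a map $z\mapsto p\cdot Oz$ as above.
\end{theorem}

\subsection{Potentials}
For a nonnegative measure $\mu$ on $\G$ and $r>0$, set
\[
I_r\mu(p)=\sum_{j\ge0}2^{-j/2}\,\frac{\mu(B(p,2^{-j}r))}{(2^{-j}r)^Q}.
\]
By Fubini's theorem,
\begin{equation}\label{potential}
\int_\G I_r\mu\,dp\le C\mu(\G).
\end{equation}

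\section{Contact vector fields of bounded deformation}\label{sec3}
We identify a vector field with the map $\bb=b^1+\dots+b^s:\G\to\g$ of its coefficients in the left-invariant frame, where $b^i$ takes values in $V_i$. Velocities of curves are read in the same way. A field $\bb\in L^1_{\rm loc}$ is \emph{contact} if, in the sense of distributions,
\begin{equation}\label{contact}
X_eb^{i+1}=[b^i,e]\qquad\text{for every }e\in V_1,\ i=1,\dots,s-1.
\end{equation}
This says that $[\bb,X_e]$ is horizontal, see \cite[Section 4]{SVV}. The \emph{deformation} of $\bb$ is the distribution $E\bb$, with values in the symmetric endomorphisms of $V_1$, defined by
\[
\langle E\bb\,e,e\rangle=X_e\langle b^1,e\rangle\qquad\text{for every }e\in V_1.
\]
We write $\bb\in BD_{\mathcal H}$ if $\bb$ is contact and $E\bb$ is a Radon measure.

The pull-back of $\bb$ by $z\mapsto p\cdot\delta_rz$ is
\[
\bb^{p,r}(z)=\delta_{1/r}\bb(p\cdot\delta_rz).
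\]
This operation preserves $BD_{\mathcal H}$ and $\KK$. For every bounded Borel set $A$,
\begin{equation}\label{scaling}
E\bb^{p,r}(A)=r^{-Q}E\bb(p\cdot\delta_rA).
\end{equation}
The elements of $\KK$ are polynomial contact fields with zero deformation. Conversely, the local flow of a polynomial contact field with zero deformation consists of local isometries. By Theorem \ref{isometries}, such a field belongs to $\KK$.

\begin{example}
In the first Heisenberg group, with $[Y,X]=4T$, contact fields have the form $\bb=(Y\psi)X-(X\psi)Y-4\psi T$. The field $\bb$ belongs to $BD_{\mathcal H}$ when $XY\psi$, $YX\psi$ and $(XX-YY)\psi$ are measures. Nothing is required of $(XX+YY)\psi$. Ornstein's non-inequality \cite{O}, applied to functions $\psi$ independent of the vertical variable, shows that this class is strictly larger than that of horizontal $BV$ contact fields.
\end{example}

\subsection{The divergence}
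\begin{proposition}\label{divergence}
There is a symmetric endomorphism $P_0\ge0$ of $V_1$ such that $P_0a=a$ for every central $a\in V_1$, and $\divv\bb=\tr(P_0E\bb)$ for every contact field $\bb$.
\end{proposition}
\begin{proof}
For $A\in\operatorname{End}(V_1)$, let $A^{(i)}=\sum_{l=1}^i\mathrm{Id}\otimes\dots\otimes A\otimes\dots\otimes\mathrm{Id}$ act on $V_1^{\otimes i}$, with $A$ in the $l$-th place. Define $P_0$ by
\[
\tr(P_0A)=\sum_{i=1}^s\tr\big(\pi_iA^{(i)}\pi_i^*\big)\qquad\text{for every }A.
\]
The right-hand side is invariant under transposition of $A$ and is nonnegative for $A\ge0$. Hence $P_0$ is symmetric and nonnegative. If the range of $A$ is central, only the term $i=1$ survives, and it equals $\tr A$. This gives $P_0a=a$ for central $a$.

Averaging left translates of $\bb$, we may assume that $\bb$ is smooth. Fix $p$ and set $\Lambda\xi=X_\xi b^i(p)$ for $\xi\in V_i$, so that $\divv\bb(p)=\tr\Lambda$. By \cite[Proposition 4.2]{SVV}, $X_\xi b^{i+1}=[b^1,\xi]$ for $\xi\in V_i$. Therefore, for $e\in V_1$,
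\[
\Lambda[e,\xi]=X_e[b^1,\xi](p)-X_\xi[b^i,e](p)=[\Lambda e,\xi]+[e,\Lambda\xi].
\]
With $A=\Lambda|_{V_1}$ we obtain $\Lambda\pi_i=\pi_iA^{(i)}$. Since $\pi_i\pi_i^*=\mathrm{Id}$, we conclude that $\tr\Lambda=\tr(P_0A)=\tr(P_0E\bb(p))$.
\end{proof}

From now on, $P=P_0$ if $\G$ has an abelian factor, and $P=0$ otherwise. In both cases $P\ge0$, and $P-\mathrm{Id}$ vanishes on the central vectors of $V_1$. Consequently,
\begin{equation}\label{Pa}
|Pa-a|\le C\max\{|[a,e]|:e\in V_1,\ |e|=1\}\qquad\text{for every }a\in V_1.
\end{equation}

\subsection{A Poincar\'e-Korn inequality}
The next proof follows the usual scheme for operators with finite-dimensional kernel. See \cite{IV} for related representation formulas on Carnot groups.

\begin{theorem}\label{korn}
There is $\kappa=\kappa(\G)\in(0,1)$ such that for every $\vv\in BD_{\mathcal H}$ there is $k\in\KK$ with
\begin{equation}\label{korneq}
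\|\vv-k\|_{L^1(B_\kappa)}\le C|E\vv|(B_1).
\end{equation}
\end{theorem}
\begin{proof}
For an arbitrary field $\vv$, let $\mathcal A\vv$ be the list formed by $E\vv$ and by the expressions $X_ev^{i+1}-[v^i,e]$, with $e$ in a basis of $V_1$.

\emph{Step 1.} Let $\mathcal P_l$ be the space of fields whose $i$-th component is a polynomial which is homogeneous of degree $i+l$ under dilations. We have $\KK\subseteq\bigoplus_{l\le0}\mathcal P_l$, so $\mathcal A$ is injective on $\mathcal P_l$ for $l\ge1$.

Let $Y$ be a homogeneous left-invariant differential operator of degree $i+l$, with $l\ge1$. For smooth $\vv$, the value $Yv^i(0)$ depends only on the $\mathcal P_l$-part of the Taylor series of $\vv$. By injectivity, it is a linear function of a finite jet of $\mathcal A\vv$ at $0$. By left-invariance, $Yv^i=Y'\mathcal A\vv$ everywhere, for some left-invariant operator $Y'$. This identity extends to distributions.

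Every Euclidean derivative $\partial^I$ of order $s+1$ is a combination, with polynomial coefficients, of homogeneous left-invariant operators of degree at least $s+1$. Hence $\partial^I\vv=D_I\mathcal A\vv$, where $D_I$ is a differential operator with polynomial coefficients.

If $\zeta$ is a test function in a cube and its moments of order at most $s$ vanish, then $\zeta=\sum_{|I|=s+1}\partial^I\zeta_I$. Here the $\zeta_I$ are test functions in the same cube which depend linearly and continuously on $\zeta$. For such $\zeta$ and $\vv\in BD_{\mathcal H}$ we deduce that
\begin{equation}\label{moments}
\Big|\int\zeta\,\vv\,dz\Big|\le C\|\zeta\|_{C^l}|E\vv|(B_C),
\end{equation}
where $C$ and $l$ depend on $\G$ and on the cube.

\emph{Step 2.} Fix a test function $\omega$ with integral $1$ and with vanishing moments of orders $1,\dots,s$. Set $\vv_r(p)=\int\omega(z)\vv(p\cdot\delta_rz)\,dz$. We apply \eqref{moments} to $\vv^{p,r}$ and $\zeta=\omega-2^Q\omega\circ\delta_2$. Since $|\delta_r\xi|\le r|\xi|$ for $r\le1$, we get
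\[
|\vv_r(p)-\vv_{r/2}(p)|\le Cr^{1-Q}|E\vv|(B(p,Cr)).
\]
Integration in $p$ and summation over dyadic $r$ give $\|\vv-\vv_1\|_{L^1(B_1)}\le C|E\vv|(B_C)$.

Next, $\vv_1(p)=\int\omega(p^{-1}\cdot q)\vv(q)\,dq$. The moments of order at most $s$ of $q\mapsto\omega(p^{-1}\cdot q)$ are polynomials in $p$ of degree at most $s^2$. Thus \eqref{moments} bounds the derivatives of $\vv_1$ of order $s^2+1$ by $C|E\vv|(B_C)$ on a Euclidean ball containing $B_1$. By Taylor's formula, there is a polynomial field $\mathbf p$ of degree at most $s^2$ with $\|\vv-\mathbf p\|_{L^1(B_1)}\le C|E\vv|(B_C)$.

\emph{Step 3.} The norm of $\mathcal A\mathbf p$ in the dual of $C^1_c(B_1)$ is at most $C\|\vv-\mathbf p\|_{L^1(B_1)}+|E\vv|(B_1)$. As a function of $\mathbf p$, this norm is a seminorm on a finite-dimensional space, and its kernel is contained in $\KK$. Hence $\|\mathbf p-k\|_{L^1(B_1)}\le C|E\vv|(B_C)$ for some $k\in\KK$. A dilation gives \eqref{korneq}.
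\end{proof}

\begin{corollary}\label{chain}
There is $N_1=N_1(\G)$ with the following property. Let $\vv$ and $k$ be as in Theorem \ref{korn}, let $A\subseteq B_R$ be a connected open set containing $0$, and let $A^t$ be its $t$-neighborhood for $d$, where $0<t\le1$. Then
\[
\|\vv-k\|_{L^1(A)}\le C(\G,R)\,t^{-N_1}|E\vv|(B_1\cup A^t).
\]
\end{corollary}
\begin{proof}
In this proof the constants also depend on $R$. Set $m=|E\vv|(B_1\cup A^t)$. Cover $A$ by at most $Ct^{-Q}$ balls $B(p_i,\kappa t/3)$, with $p_i\in A$ and $p_0=0$. Theorem \ref{korn} and \eqref{scaling} give $k_i\in\KK$ with $\|\vv-k_i\|_{L^1(B(p_i,\kappa t))}\le Cm$.

If two of the small balls meet, then $\|k_i-k_l\|_{L^1(B(p_i,\kappa t/3))}\le Cm$. These fields are polynomials of bounded degree, so \eqref{ballbox} gives $\|k_i-k_l\|\le Ct^{-N'}m$ for some $N'=N'(\G)$. The same bound holds for $k-k_0$. Since $A$ is connected, $\|k-k_i\|\le Ct^{-N'-Q}m$ for every $i$. It remains to sum over $i$.
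\end{proof}

\begin{corollary}\label{pointwise}
Let $\vv\in BD_{\mathcal H}$ and $H(x)=I_1|E\vv|(x)+\|\vv\|_{L^1(B(x,1))}$. If $x,x'$ are Lebesgue points of $\vv$ with $d(x,x')\le\kappa/2$, then
\[
|\vv(x)|\le CH(x),\qquad|\vv(x)-\vv(x')|\le Cd(x,x')^{1/2}\big(H(x)+H(x')\big).
\]
\end{corollary}
\begin{proof}
We may assume that $x=0$. Set $H=H(0)$ and $t_j=2^{-j}$. Theorem \ref{korn} gives $k_j\in\KK$ with $\|(\vv-k_j)^{0,t_j}\|_{L^1(B_\kappa)}\le C2^{j/2}H$. It follows that
\[
\|k_0\|\le CH,\qquad\|(k_{j+1}-k_j)^{0,t_j}\|\le C2^{j/2}H,\qquad\fint_{B_{\kappa t_j}}|\vv-k_j|\le Ct_j^{1/2}H.
\]
By the second bound, $k_{j+1}-k_j$ differs from its value at $0$ by at most $C2^{j/2}Hd(z,0)$ at each $z\in B_{t_j}$. Summing, we get $|k_j-k_j(0)|\le Ct_j^{1/2}H$ on $B_{t_j}$. Hence $\fint_{B_{\kappa t_j}}|\vv-k_j(0)|\le Ct_j^{1/2}H$.

It follows that $|k_{j+1}(0)-k_j(0)|\le Ct_j^{1/2}H$ and $k_j(0)\to\vv(0)$. Thus $|\vv(0)|\le CH$ and $\fint_{B_t}|\vv-\vv(0)|\le Ct^{1/2}H$ for $t\le\kappa$. We apply the last bound at $x$ and at $x'$, and use $B(x,t)\subseteq B(x',2t)$ for $t=d(x,x')$.
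\end{proof}

\section{Deformations with almost constant direction}\label{sec4}
We first consider smooth contact fields $\ww$ such that, on some ball,
\begin{equation}\label{direction}
|E\ww-\lambda M|\le\mm,
\end{equation}
where $M$ is a constant symmetric endomorphism of $V_1$ and $\lambda\ge0$ is an arbitrary function. For a unit vector $e\in V_1$, let $\sg(e)\in\{-1,1\}$ be any sign with $\sg(e)\langle Me,e\rangle\ge0$. Along every horizontal segment in the ball,
\begin{equation}\label{monotone}
t\longmapsto\sg(e)\langle w^1(z\cdot te),e\rangle+\mm t\qquad\text{is nondecreasing.}
\end{equation}

\begin{lemma}\label{submean}
If \eqref{direction} holds on $B(p,r)$, with $r\le1$, then $|\ww(p)|\le C\fint_{B(p,r)}|\ww|+Cr\mm$.
\end{lemma}
\begin{proof}
Let $(e_l)_l$ be a basis of $V_1$. By \eqref{monotone},
\begin{equation}\label{onestep}
|w^1(z)|\le C\sum_{l,\pm}|w^1(z\cdot(\pm re_l))|+Cr\mm,
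\end{equation}
provided the segments involved lie in $B(p,r)$. The constant is locally uniform in the basis.

For some $\ell=\ell(\G)$, the product map $V_1^\ell\to\G$ is onto \cite[Lemma 1.40]{FS}. It is polynomial, so by Sard's theorem it is a submersion outside a proper algebraic set. We can therefore choose $\ell$ bases $(e_{1,l})_l,\dots,(e_{\ell,l})_l$, made of vectors shorter than $1/\ell$, such that all the tuples $(\pm e_{1,l_1},\dots,\pm e_{\ell,l_\ell})$ are regular points. Iterating \eqref{onestep},
\[
|w^1(p)|\le C\sum\big|w^1\big(p\cdot\delta_r\big((\pm e_{1,l_1})\cdots(\pm e_{\ell,l_\ell})\big)\big)\big|+Cr\mm.
\]
We average this inequality as the bases vary in a small compact neighborhood of the chosen ones. Each product then has a bounded density, supported in $B_1$. This proves the estimate for $w^1(p)$. Applied on smaller balls, it gives the same estimate for $\sup_{B(p,r/2)}|w^1|$. Finally, \eqref{contact} yields
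\[
\sup_{B(p,r/2)}|w^{i+1}|\le\fint_{B(p,r/2)}|w^{i+1}|+Cr\sup_{B(p,r/2)}|w^i|,
\]
and we conclude by induction on $i$.
\end{proof}

We set $\varphi(z)=|z|^2/R_0^2$ and $U_t=\{\varphi<t\}$. The constants $R_0$ and $R$ are fixed from now on so that
\[
B_1\subseteq U_{1/2},\qquad\overline{U_2}\subseteq B_{R-4}.
\]
The next lemma says that a field as in \eqref{direction} which is small in $U_t$ is almost tangent to $\partial U_t$.

\begin{lemma}\label{tangent}
Let $1\le\varphi(x)\le2$ and $0<h<1$. Let $\ww$ be a smooth contact field on $B(x,1)$ with $|\ww|\le1$. Assume that \eqref{direction} holds there with $\mm=1$ and $\tr(PM)=0$, and that
\[
|\ww|\le h\qquad\text{on }B(x,1)\cap U_{\varphi(x)-h}.
\]
Then $|X_{\ww(x)}\varphi(x)|\le Ch^\beta$, where $\beta=\min\{1/30,1/s\}$.
\end{lemma}
\begin{proof}
We may assume that $h$ is small. The point $(1-h)x$ lies in $U_{\varphi(x)-h}$, at distance at most $Ch^{1/s}$ from $x$. By \eqref{contact}, $|w^i(x)|\le Ch^{1/s}$ for $i\ge2$.

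Set $a=w^1(x)$ and $\epsilon=h^{1/5}$, and let $\nu\in V_1$ be the horizontal gradient of $\varphi$ at $x$. It remains to prove that $|\langle a,\nu\rangle|\le C\epsilon^{1/6}$. We may assume that $|\langle a,\nu\rangle|\ge\epsilon^{1/6}$. With $\hat a=a/|a|$, this implies
\begin{equation}\label{nondeg}
|\nu|\ge|\langle\hat a,\nu\rangle|\ge\epsilon^{1/6},\qquad|a|\ge c\epsilon^{1/6}.
\end{equation}

We shall use the following observation. Let $e\in V_1$ be a unit vector with $\langle e,\nu\rangle\ge\sigma$, where $0<\sigma\le1$. Let $h\le t\le c\sigma^2$ and $d(z,x)\le t$. Then
\begin{equation}\label{enter}
z\cdot(-C_1t\sigma^{-1}e)\in U_{\varphi(x)-h},
\end{equation}
provided $C_1$ is chosen large and then $c$ small. Indeed, $\varphi(z)\le\varphi(x)+Ct$, and along the segment $X_e\varphi\ge\sigma-C(t+C_1t/\sigma)\ge\sigma/2$.

\emph{Step 1: the trace condition.} Let $d(z,x)\le\epsilon^3$. By \eqref{enter} with $t=\epsilon^3$ and $\sigma=\epsilon$, and by \eqref{monotone},
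\begin{equation}\label{sign}
\sg(e)\langle w^1(z),e\rangle\ge-h-C_1\epsilon^2\ge-\epsilon\qquad\text{if }|e|=1\text{ and }\langle e,\nu\rangle\ge\epsilon.
\end{equation}
If $\langle Me,e\rangle=0$, both signs are admissible. Hence $|\langle a,e\rangle\langle e,\nu\rangle|\le C\epsilon|e|^2$ for all such $e$.

The symmetric matrix $P^{1/2}MP^{1/2}$ has trace zero, so it has zero diagonal in some orthonormal basis $(f_l)_l$. The vectors $e_l=P^{1/2}f_l$ satisfy $\langle Me_l,e_l\rangle=0$ and $\sum_le_l\otimes e_l=P$. Therefore
\begin{equation}\label{Panu}
|\langle Pa,\nu\rangle|\le C\epsilon.
\end{equation}

\emph{Step 2: the horizontal velocities near $x$ are parallel.} Let $d(z,x)\le\epsilon^3$ and $a'=w^1(z)$. Applying \eqref{sign} at $z$ and at $x$, we get $\langle a,e\rangle\langle a',e\rangle\ge-\epsilon$ for every unit vector with $|\langle e,\nu\rangle|\ge\epsilon$. By \eqref{nondeg}, every unit vector is within $C\epsilon^{5/6}$ of such a vector. Hence
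\[
\langle a,e\rangle\langle a',e\rangle\ge-C\epsilon^{5/6}\qquad\text{for every unit vector }e\in V_1.
\]
If $a'\ne|a'|\hat a$, we choose $e$ parallel to $a'-|a'|\hat a$. The left-hand side then equals $\frac12(\langle a,a'\rangle-|a||a'|)$. Thus
\begin{equation}\label{parallel}
\big|a'-|a'|\hat a\big|^2=\frac{2|a'|}{|a|}\big(|a||a'|-\langle a,a'\rangle\big)\le C\epsilon^{2/3}.
\end{equation}

\emph{Step 3: the vector $a$ is almost central.} If $s=1$ it is central, so assume that $s\ge2$. By \eqref{contact} and \eqref{parallel}, for every unit vector $e\in V_1$,
\begin{equation}\label{w2}
\big|X_ew^2-|w^1|\,[\hat a,e]\big|\le C\epsilon^{1/3}\qquad\text{on }B(x,\epsilon^3).
\end{equation}
Let $d(z,x)\le\epsilon^4$. We apply \eqref{enter} with $t=\epsilon^4$, $\sigma=\epsilon^{1/6}$ and $e=\pm\hat a$. The corresponding segment stays in $B(x,\epsilon^3)$, and $[\hat a,e]=0$. So \eqref{w2} gives
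\begin{equation}\label{w2small}
|w^2(z)|\le h+C\epsilon^{4-1/6}\epsilon^{1/3}\le C\epsilon^{4+1/6}.
\end{equation}
Now let $e$ be a unit vector with $\langle e,\hat a\rangle\ge1/2$. By \eqref{monotone}, on the segment from $x$ to $x\cdot(\sg(e)\epsilon^4e)$ we have
\[
|w^1|\ge\langle w^1,e\rangle\ge|a|/2-\epsilon^4\ge|a|/4.
\]
Integrating \eqref{w2} on this segment and using \eqref{w2small} at both ends, we obtain $|[a,e]|\le C\epsilon^{1/6}$. By linearity, this bound extends to all unit vectors $e\in V_1$.

By \eqref{Pa}, $|Pa-a|\le C\epsilon^{1/6}$. Together with \eqref{Panu}, this concludes the proof.
\end{proof}

We now pass to fields of bounded deformation. Define
\[
\mathcal R\vv(x)=X_{\vv(x)}\varphi(x)-X^r_{\vv(0)}\varphi(x).
\]
This is the derivative of $\varphi(y^{-1}\cdot x)$ at $y=0$ when both $x$ and $y$ move with velocity $\vv$. Notice that $\mathcal Rk=0$ for every $k\in\KK$.

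For $x\in B_R$, the map $q\mapsto x^{-1}\cdot q\cdot x$ is linear, has determinant $1$, and has norm at most a constant $C_0$. For $\theta>0$ we set
\[
I_r^\theta\mu(p)=I_r\mu(p)+\fint_{\{|q|<C_0\theta\}}I_r\mu(p\cdot\delta_rq)\,dq.
\]
By right-invariance of Lebesgue measure, \eqref{potential} also holds for $I_r^\theta$.

\begin{proposition}\label{local}
There are $h_0>0$ and $N\ge1$, depending only on $\G$, with the following property. Let $0<h\le h_0$, $0<\theta\le h^2$ and $\vv\in BD_{\mathcal H}$, with $|E\vv|(B_R)\le\mm$. Assume that
\begin{equation}\label{weakdirection}
\Big|\int\zeta\,dE\vv-M\int\zeta\lambda\,dz\Big|\le\mm\big(\|\zeta\|_{L^1}+\theta^{n+1}\|\zeta\|_{C^1}\big)\qquad\text{for every }\zeta\in C_c^1(B_R),
\end{equation}
where $0\le\lambda\in L^1(B_R)$ and $M$ is symmetric with $\tr(PM)=0$. If $0$ and $x$ are Lebesgue points of $\vv$ and $1\le\varphi(x)\le2$, then
\[
|\mathcal R\vv(x)|\le C\Big(h^\beta\mm+h^{-N}|E\vv|(U_{\varphi(x)-3h})+I_1|E\vv|(0)+\theta^{\frac1{2s}}I_1^\theta|E\vv|(x)\Big).
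\]
\end{proposition}
\begin{proof}
We may assume that $\mm>0$. Set $\mm_0=|E\vv|(U_{\varphi(x)-3h})$. We subtract from $\vv$ the field $k$ of Theorem \ref{korn}, which changes neither $E\vv$ nor $\mathcal R\vv$. The function $\varphi$ is Lipschitz for $d$ on $B_R$. Hence Corollary \ref{chain}, with $t=1$ and with $t=ch$, gives
\begin{equation}\label{L1bounds}
\|\vv\|_{L^1(B_{R-1})}\le C\mm,\qquad\|\vv\|_{L^1(U_{\varphi(x)-4h})}\le Ch^{-N_1}\mm_0.
\end{equation}
By Corollary \ref{pointwise},
\begin{equation}\label{center}
|\vv(0)|\le CI_1|E\vv|(0)+Ch^{-N_1}\mm_0.
\end{equation}

Let $\omega_\theta\ge0$ be a standard Euclidean mollifier supported in $\{|q|<\theta\}$, and set
\[
\ww(z)=\int\omega_\theta(q)\vv(q\cdot z)\,dq.
\]
This is a smooth contact field. We write $q\cdot x=x\cdot(x^{-1}\cdot q\cdot x)$ and use Corollary \ref{pointwise}, \eqref{ballbox} and \eqref{L1bounds} to get
\begin{equation}\label{mollerror}
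|\ww(x)-\vv(x)|\le C\fint_{\{|q|<C_0\theta\}}|\vv(x\cdot q)-\vv(x)|\,dq\le C\theta^{\frac1{2s}}\big(I_1^\theta|E\vv|(x)+\mm\big).
\end{equation}

For $z\in B(x,2)$ we have $E\ww(z)=\int\zeta\,dE\vv$, where $\zeta(p)=\omega_\theta(p\cdot z^{-1})$. Here $\zeta\ge0$, $\|\zeta\|_{L^1}=1$ and $\|\zeta\|_{C^1}\le C\theta^{-n-1}$. By \eqref{weakdirection}, $\ww$ satisfies \eqref{direction} on $B(x,2)$, with the same $M$ and with $C\mm$ in place of $\mm$. Lemma \ref{submean} and \eqref{L1bounds} give $|\ww|\le C\mm$ on $B(x,1)$.

Since $\theta\le h^2$, we also have $\|\ww\|_{L^1(U_{\varphi(x)-5h})}\le Ch^{-N_1}\mm_0$. Lemma \ref{submean}, applied on balls of radius $ch$, gives
\[
|\ww|\le Ch^{-N_1-Q}\mm_0+Ch\mm\qquad\text{on }B(x,1)\cap U_{\varphi(x)-6h}.
\]
Set $N=N_1+Q+1$. After division by $C(\mm+h^{-N}\mm_0)$, the field $\ww$ satisfies the assumptions of Lemma \ref{tangent}, with $6h$ in place of $h$. Thus $|X_{\ww(x)}\varphi(x)|\le Ch^\beta(\mm+h^{-N}\mm_0)$. We conclude by \eqref{center}, \eqref{mollerror} and $\theta^{1/(2s)}\le h^\beta$.
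\end{proof}

\section{Separation of trajectories}\label{sec5}
A time-dependent field $\bb\in L^1(0,\bar\tau;L^1_{\rm loc}(\G;\g))$ is a \emph{contact velocity of bounded deformation} if $\bb_\tau\in BD_{\mathcal H}$ for a.e.\ $\tau$ and, for every bounded open set $\Omega$,
\[
\EE=\EE(\bb,\Omega)=\int_0^{\bar\tau}|E\bb_\tau|(\Omega)\,d\tau<\infty.
\]
We also set
\[
D=D(\bb,\Omega)=\begin{cases}
\int_0^{\bar\tau}\|\divv\bb_\tau\|_{L^\infty(\Omega)}\,d\tau&\text{if $\G$ has an abelian factor,}\\
0&\text{otherwise.}
\end{cases}
\]
Let $\Gamma=C([0,\bar\tau];\G)$. We say that $\gamma\in\Gamma$ stays \emph{well inside} $\Omega$ if $B(\gamma(\tau),1)\subseteq\Omega$ for every $\tau$. A finite Borel measure $\eta$ on $\Gamma$ has \emph{compression at most $L$} if, for every $\tau$, its image under $\gamma\mapsto\gamma(\tau)$ is at most $L\LL^n$. For an absolutely continuous curve we write
\[
\Delta_\gamma(\tau)=|\dot\gamma(\tau)-\bb(\tau,\gamma(\tau))|.
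\]

\begin{theorem}\label{main}
There are $\alpha>0$ and $C$, depending only on $\G$, with the following property. Let $\bb$ be a contact velocity of bounded deformation and let $\Omega$ be a bounded open set. Let $\eta$ have compression at most $L$ and be concentrated on absolutely continuous curves which stay well inside $\Omega$. Let $0<\eps<\varrho\le1$ and $\tau_0\in[0,\bar\tau]$, and set
\[
\TT=(1+D)\,\eta(\Gamma)+L\EE+\eps^{-s}\int_\Gamma\int_0^{\bar\tau}\Delta_\gamma\,d\tau\,d\eta(\gamma).
\]
Then there is a Borel set $Z\subseteq\Gamma$ with
\begin{equation}\label{Zbound}
\eta(Z)\le C\,\TT\,\big(\log(\varrho/\eps)\big)^{-\alpha}
\end{equation}
such that, for all $\gamma,\gamma'\in\Gamma\setminus Z$,
\[
d(\gamma(\tau_0),\gamma'(\tau_0))\ge\varrho\quad\Longrightarrow\quad\min_{\tau\in[0,\bar\tau]}d(\gamma(\tau),\gamma'(\tau))>\eps.
\]
\end{theorem}

The core of the proof is the case of two colors.

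\begin{proposition}\label{twocolors}
In the setting of Theorem \ref{main}, let $A,A'\subseteq\Gamma$ be Borel sets with $d(\gamma(\tau_0),\gamma'(\tau_0))\ge\varrho$ for all $\gamma\in A$ and $\gamma'\in A'$. Then there is a Borel set $Z$ satisfying \eqref{Zbound} such that $d(\gamma(\tau),\gamma'(\tau))>\eps$ for all $\tau$, all $\gamma\in A\setminus Z$ and all $\gamma'\in A'\setminus Z$.
\end{proposition}
\begin{proof}
We may assume that $0<\TT<\infty$. We may also assume that $\log(\varrho/\eps)$ is large, since otherwise $Z=\Gamma$ works. After removing an $\eta$-null set, every curve in $A\cup A'$ is absolutely continuous and stays well inside $\Omega$. By the compression bound, we can also require that it lies at a Lebesgue point of $\bb_\tau$ for a.e.\ $\tau$.

With $N$ as in Proposition \ref{local}, define $\theta$, $h$ and $\alpha$ by
\[
\theta^{-2n-3}=\log(\varrho/\eps),\qquad\theta=h^{2s(N+3)},\qquad\alpha=\frac{\beta}{2s(N+3)(2n+3)}.
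\]
We have to remove a set of measure at most $Ch^\beta\TT$. Set
\[
J=\lceil\theta^{-2n-2}\rceil,\qquad r_j=\frac{\varrho}{10R}\,\theta^{(n+2)j}\quad\text{for }j=0,\dots,J.
\]
Since $\theta$ is small,
\begin{equation}\label{lastscale}
r_j\ge\eps/\theta\qquad\text{for every }j.
\end{equation}
Let $\mu_\tau$ be the restriction of $|E\bb_\tau|$ to $\Omega$, and let $\mu=d\tau\otimes\mu_\tau$. The mass of $\mu$ is $\EE$.

\emph{Step 1: choice of the scale.} Set $f_\tau=\divv\bb_\tau/\tr P$ if $P\ne0$, and $f_\tau=0$ otherwise. Let $\sigma_\tau$ be the restriction of $E\bb_\tau-f_\tau\mathrm{Id}$ to $\Omega$. By Proposition \ref{divergence}, $\tr(P\sigma_\tau)=0$ and $|\sigma_\tau|\le C\mu_\tau$. Define, for $j<J$,
\[
\sigma_\tau^J(p)=\frac{\sigma_\tau(B(p,Rr_J))}{|B_{Rr_J}|},\qquad\sigma_\tau^j(p)=\fint_{B(p,Rr_j)}\sigma_\tau^{j+1},\qquad\mathsf e_j(\tau,p)=\fint_{B(p,Rr_j)}|\sigma_\tau^{j+1}|-|\sigma_\tau^j(p)|.
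\]
Then $\mathsf e_j\ge0$ and $\int\mathsf e_j\,dp=\|\sigma_\tau^{j+1}\|_{L^1}-\|\sigma_\tau^j\|_{L^1}$. Hence $\sum_j\iint\mathsf e_j\,dp\,d\tau\le C\EE$.

For $F\subseteq A$, consider the open tube
\[
T_j(F)=\{(\tau,p):d(p,\gamma(\tau))<2Rr_j\text{ for some }\gamma\in F\},
\]
and set
\[
W_j=\inf\big\{L\mu(T_j(F))+h^{-1}\eta(A\setminus F):F\subseteq A\text{ Borel}\big\}.
\]
We have $0\le W_{j+1}\le W_j\le\TT$. Therefore there is $j<J$ with
\begin{equation}\label{goodscale}
W_j-W_{j+1}+L\iint\mathsf e_j\,dp\,d\tau\le C\theta^{2n+2}\TT.
\end{equation}
We fix this $j$ and write $r=r_j$. We choose $F$ which attains $W_j$ up to an error $\theta\TT$. Then
\begin{equation}\label{AF}
\eta(A\setminus F)\le2h\TT.
\end{equation}
Every Borel set $F'\subseteq F$ is a competitor for $W_{j+1}$. By \eqref{goodscale}, it follows that
\begin{equation}\label{tubes}
L\mu\big(T_j(F)\setminus T_{j+1}(F')\big)\le h^{-1}\eta(F\setminus F')+C\theta\TT.
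\end{equation}

\emph{Step 2: the direction of the deformation.} Set
\[
\bar\mu(\tau,y)=r^{-Q}\mu_\tau(B(y,2Rr)),\qquad\mm(\tau,y)=C\big(\bar\mu(\tau,y)+\theta^{-2n-2}\mathsf e_j(\tau,y)+\|f_\tau\|_{L^\infty(\Omega)}\big).
\]
We claim that, for a.e.\ $\tau$ and whenever $B(y,1)\subseteq\Omega$, the field $\vv=\bb_\tau^{y,r}$ satisfies $|E\vv|(B_R)\le\mm(\tau,y)$ and \eqref{weakdirection}. The first bound follows from \eqref{scaling}.

For the second, let $S(z)=\sigma_\tau^{j+1}(y\cdot\delta_rz)$ and $\lambda=|S|$. Let $M=\sigma_\tau^j(y)/|\sigma_\tau^j(y)|$, with $M=0$ if $\sigma_\tau^j(y)=0$. Then $\tr(PM)=0$. The function $\sigma_\tau^{j+1}$ is obtained from $\sigma_\tau$ by averages whose radii add up to at most $2Rr_{j+1}$. Hence $\int_{B_R}\lambda\le C\bar\mu$, and for $\zeta\in C_c^1(B_R)$
\[
\Big|\int\zeta\,dE\vv-\int\zeta S\,dz\Big|\le C\theta^{n+2}\bar\mu\,\|\zeta\|_{C^1}+C\|f_\tau\|_{L^\infty(\Omega)}\|\zeta\|_{L^1}.
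\]
Moreover, $|S-\lambda M|^2\le2\lambda(\lambda-\langle S,M\rangle)$, and the mean of $\lambda-\langle S,M\rangle$ on $B_R$ is $\mathsf e_j(\tau,y)$. By the Cauchy-Schwarz inequality,
\[
\int_{B_R}|S-\lambda M|\,dz\le C(\bar\mu\,\mathsf e_j)^{1/2}\le C\theta^{n+1}\big(\bar\mu+\theta^{-2n-2}\mathsf e_j\big).
\]
This proves the claim. The compression bound and \eqref{goodscale} give
\begin{equation}\label{mbound}
\int_\Gamma\int_0^{\bar\tau}\mm(\tau,\gamma(\tau))\,d\tau\,d\eta(\gamma)\le C\TT.
\end{equation}

\emph{Step 3: the exceptional set.} Let $C_2=C_2(\G)$ be a large constant, to be fixed in Step 4. For $\gamma\in F$ set
\[
\ell_\gamma(\tau)=C_2\Big(\theta^{\frac1{2s}}I_r^\theta\mu_\tau(\gamma(\tau))+r^{-s}\Delta_\gamma(\tau)\Big).
\]
By \eqref{potential} and \eqref{lastscale}, $\int_F\int_0^{\bar\tau}\ell_\gamma\,d\tau\,d\eta\le C\theta^{1/(2s)}\TT=Ch^{N+3}\TT$. By Chebyshev's inequality and inner regularity, there is a compact set $F'\subseteq F$ with
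\begin{equation}\label{FF}
\eta(F\setminus F')\le Ch^{N+2}\TT,\qquad\int_0^{\bar\tau}\ell_\gamma\,d\tau\le h\quad\text{for every }\gamma\in F'.
\end{equation}
Let $\mu^*=d\tau\otimes\mu^*_\tau$ be the restriction of $\mu$ to $T_j(F)\setminus T_{j+1}(F')$. By \eqref{tubes}, the mass of $L\mu^*$ is at most $Ch^{N+1}\TT$. For $\gamma'\in A'$ set
\[
\ell'_{\gamma'}(\tau)=C_2\Big(h^\beta\mm(\tau,\gamma'(\tau))+h^{-N}r^{-Q}\mu_\tau^*\big(B(\gamma'(\tau),Rr)\big)+I_r\mu_\tau^*(\gamma'(\tau))+r^{-s}\Delta_{\gamma'}(\tau)\Big).
\]
By \eqref{mbound}, \eqref{potential} and \eqref{lastscale}, $\int_{A'}\int_0^{\bar\tau}\ell'_{\gamma'}\,d\tau\,d\eta\le Ch^\beta\TT$. In view of \eqref{AF} and \eqref{FF}, the set
\[
Z=(A\setminus F')\cup\Big\{\gamma'\in A':\int_0^{\bar\tau}\ell'_{\gamma'}\,d\tau>\frac12\Big\}
\]
has measure at most $Ch^\beta\TT$.

\emph{Step 4: the remaining curves stay apart.} We may assume that $F'\ne\emptyset$. Fix $\gamma'\in A'\setminus Z$. We treat the times $\tau\ge\tau_0$, since the argument for $\tau\le\tau_0$ is symmetric. For $\gamma\in F'$ set
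\[
x_\gamma(\tau)=\delta_{1/r}\big(\gamma'(\tau)^{-1}\cdot\gamma(\tau)\big),\qquad\psi_\gamma(\tau)=\varphi(x_\gamma(\tau))+\int_{\tau_0}^\tau\ell'_{\gamma'}\,dt.
\]
We have $\psi_\gamma(\tau_0)>2$, because $d(x_\gamma(\tau_0),0)\ge10R$. We claim that
\begin{equation}\label{claim}
\psi_\gamma(\tau)>2-2h\qquad\text{for every }\gamma\in F'\text{ and }\tau\ge\tau_0.
\end{equation}
This implies $\varphi(x_\gamma(\tau))\ge1$. Hence $d(\gamma(\tau),\gamma'(\tau))\ge r>\eps$, as required.

Suppose that \eqref{claim} fails. Since $F'$ is compact, there is a first time $\tau_2$ at which $\psi_\gamma(\tau_2)=2-2h$ for some $\gamma\in F'$. Fix this $\gamma$, and let $\tau_1$ be the last time before $\tau_2$ with $\psi_\gamma(\tau_1)=2$. For $\tau\in(\tau_1,\tau_2)$, write $x=x_\gamma(\tau)$ and $y=\gamma'(\tau)$. By the choice of $\tau_1$ and $\tau_2$,
\[
1\le\varphi(x)\le2,\qquad\varphi(x_{\tilde\gamma}(\tau))\ge\varphi(x)-2h\quad\text{for every }\tilde\gamma\in F'.
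\]
Thus every point of $U_{\varphi(x)-3h}$ is at distance at least $ch\ge2R\theta^{n+2}$ from all the points $x_{\tilde\gamma}(\tau)$. It is also at distance less than $2R$ from $x$. By the definition of the tubes,
\begin{equation}\label{empty}
\mu_\tau=\mu_\tau^*\qquad\text{on }y\cdot\delta_r\big(U_{\varphi(x)-3h}\big).
\end{equation}
This set contains $B(y,r)$ and is contained in $B(y,Rr)$.

Let $\vv=\bb_\tau^{y,r}$. For a.e.\ $\tau\in(\tau_1,\tau_2)$,
\[
\frac d{d\tau}\varphi(x_\gamma)=X_{\delta_{1/r}\dot\gamma}\,\varphi(x)-X^r_{\delta_{1/r}\dot\gamma'}\,\varphi(x).
\]
This differs from $\mathcal R\vv(x)$ by at most $Cr^{-s}(\Delta_\gamma+\Delta_{\gamma'})$. By Step 2 we can apply Proposition \ref{local}. Using \eqref{scaling} and \eqref{empty}, we obtain
\[
\Big|\frac d{d\tau}\varphi(x_\gamma)\Big|\le\ell_\gamma+\ell'_{\gamma'},
\]
provided $C_2$ is large enough. Hence $\dot\psi_\gamma\ge-\ell_\gamma$ a.e.\ in $(\tau_1,\tau_2)$. By \eqref{FF}, $\psi_\gamma(\tau_2)\ge2-h$, which is a contradiction.
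\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\varrho/\eps\ge4$. Using a maximal $\varrho/8$-separated set, we partition $\Omega$ into finitely many Borel cells of diameter at most $\varrho/4$, in such a way that every ball of radius $\varrho/2$ meets at most $C_3=C_3(\G)$ cells. We color each cell red with probability $1/2$, independently.

Let $A$ be the set of curves for which $\gamma(\tau_0)$ lies in a red cell. Let $A'$ be the set of curves for which $B(\gamma(\tau_0),\varrho/2)$ meets no red cell. For each coloring $\chi$, Proposition \ref{twocolors}, with $\varrho/2$ in place of $\varrho$, gives a set $Z_\chi$. Put $c_0=2^{-C_3-1}$ and
\[
Z=\{\gamma:\mathbb P(\gamma\in Z_\chi)\ge c_0/2\}\cup\{\gamma:\gamma(\tau_0)\notin\Omega\}.
\]
By Chebyshev's inequality, $Z$ satisfies \eqref{Zbound}.

Let $\gamma,\gamma'\notin Z$ be at distance at least $\varrho$ at time $\tau_0$. The cell containing $\gamma(\tau_0)$ does not meet $B(\gamma'(\tau_0),\varrho/2)$. Hence the event $\{\gamma\in A,\ \gamma'\in A'\}$ has probability at least $c_0$. For some coloring in this event, neither curve belongs to $Z_\chi$, and the conclusion follows.
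\end{proof}

\section{Well-posedness, stability and mixing}\label{sec6}
\subsection{Regular Lagrangian flows}
Following \cite{A}, a Borel map $\Phi$ is a \emph{regular Lagrangian flow} of $\bb$, with compression constant $L$, if $\Phi(\cdot,p)$ is an absolutely continuous solution of \eqref{flow} for a.e.\ $p$, and $(\Phi_\tau)_\#\LL^n\le L\LL^n$ for every $\tau$. Here $\Phi_\tau=\Phi(\tau,\cdot)$.

\begin{theorem}\label{quantitative}
Let $\Phi$ be a regular Lagrangian flow, with constant $L$, of a contact velocity $\bb$ of bounded deformation. Let $G$ be a Borel set of points whose trajectories stay well inside a bounded open set $\Omega$. Set $\TT_0=(1+D)|G|+L\EE$, and fix $\tau\in[0,\bar\tau]$.
\begin{itemize}
\item[(i)] \emph{(Stability.)} Let $\bar\Phi$ be a regular Lagrangian flow, with constant $L$, of an arbitrary field $\bar\bb$. Assume that its trajectories from $G$ also stay well inside $\Omega$. If $0<\eps<\varrho\le1$ and $\|\bb-\bar\bb\|_{L^1((0,\bar\tau)\times\Omega)}\le\eps^s$, then
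\[
\big|\{p\in G:d(\Phi_\tau(p),\bar\Phi_\tau(p))\ge\varrho\}\big|\le C(\TT_0+L)\big(\log(\varrho/\eps)\big)^{-\alpha}.
\]
\item[(ii)] \emph{(Regularity.)} For $\vartheta\in(0,1)$ and $\lambda\ge1$, there is $G'\subseteq G$ with $|G\setminus G'|\le C(\G,\vartheta)\TT_0\lambda^{-\alpha}$ such that
\[
d(\Phi_\tau(p),\Phi_\tau(q))\le d(p,q)^\vartheta\qquad\text{for all }p,q\in G'\text{ with }d(p,q)\le e^{-\lambda}.
\]
\item[(iii)] \emph{(Mixing.)} Let $A,A'\subseteq G$ and $V\subseteq\G$ be Borel sets, and let $0<2\eps<\varrho\le1$. Assume that, for every $p\in V$, the set $\Phi_\tau^{-1}(B(p,\eps))$ meets each of $A$ and $A'$ in measure at least $\kappa_0|B_\eps|$. Then
\[
\kappa_0|V|\le\big|\{p\in A:d(p,A')<\varrho\}\big|+C\TT_0\big(\log(\varrho/2\eps)\big)^{-\alpha}.
\]
In particular, if $|A\cap\overline{A'}|=0$, then $\TT_0\ge c\kappa_0|V|\,|\log\eps|^\alpha$ for all $\eps$ below a threshold which depends only on $A$, $A'$ and $\kappa_0|V|$.
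\end{itemize}
\end{theorem}
\begin{proof}
Let $\eta$ be the image of the restriction of $\LL^n$ to $G$ under $p\mapsto\Phi(\cdot,p)$.

(i) Define $\bar\eta$ in the same way from $\bar\Phi$. We apply Theorem \ref{main} to $\eta+\bar\eta$ with $\tau_0=\tau$. For this measure, $\TT\le2\TT_0+L$. The two trajectories from $p$ coincide at time $0$. So, if they are $\varrho$ apart at time $\tau$, one of them lies in $Z$.

(ii) Let $\varrho_i=\exp(-\lambda\vartheta^{(1-i)/2})$ for $i\ge0$. We apply Theorem \ref{main} to $\eta$ with $\tau_0=\tau$ and $(\varrho,\eps)=(\varrho_i,\varrho_{i+1})$, and remove all the exceptional sets. The bounds on their measures form a geometric series. If $p,q$ are not removed and $\varrho_{i+2}<d(p,q)\le\varrho_{i+1}$, then $d(\Phi_\tau(p),\Phi_\tau(q))<\varrho_i=\varrho_{i+2}^\vartheta\le d(p,q)^\vartheta$.

(iii) We apply Theorem \ref{main} to $\eta$ with $\tau_0=0$ and with $2\eps$ in place of $\eps$. Let $G_*$ consist of the points of $G$ whose trajectories lie in $Z$, together with the points $p\in A$ such that $d(p,A')<\varrho$. No ball of radius $\eps$ meets both $\Phi_\tau(A\setminus G_*)$ and $\Phi_\tau(A'\setminus G_*)$. Hence $|G_*\cap\Phi_\tau^{-1}(B(p,\eps))|\ge\kappa_0|B_\eps|$ for every $p\in V$. Integrating in $p$, we get $|G_*|\ge\kappa_0|V|$. For the last assertion, take $\varrho=\sqrt\eps$.
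\end{proof}

\begin{remark}
Suppose that $\G$ has no abelian factor. Consider contact velocities which are uniformly bounded and have locally uniformly bounded $\EE$, and assume that they have regular Lagrangian flows with a common constant $L$. By (ii), outside sets of uniformly small measure, the maps $\Phi_\tau$ agree locally with an equibounded and equicontinuous family. Hence they are precompact in $L^1_{\rm loc}$. This is the analogue of Bressan's compactness conjecture, proved for Euclidean $BV$ fields in \cite{BB}.
\end{remark}

\begin{remark}
The proof of Theorem \ref{main} involves only balls of radius less than $1/2$, so it also applies on flat tori. On the two-dimensional torus, the construction of \cite{BRC} shows that (iii) cannot hold with $\alpha=1$.
\end{remark}

\subsection{Well-posedness results}
\begin{theorem}\label{uniqueness}
Let $\bb$ be a contact velocity of bounded deformation. If $\G$ has an abelian factor, assume also that $\divv\bb\in L^1(0,\bar\tau;L^\infty_{\rm loc})$. Let $\pi$ be a finite measure on pairs of integral curves of $\bb$ with the same initial point, and assume that both marginals of $\pi$ have bounded compression. Then $\pi$ is concentrated on the diagonal. In particular, $\bb$ has at most one regular Lagrangian flow, up to null sets of initial points.
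\end{theorem}
\begin{proof}
By exhaustion, we may assume that all the curves stay well inside a ball $\Omega$. We apply Theorem \ref{main} to the sum $\eta$ of the marginals, for which $\TT$ does not depend on $\eps$. We obtain
\[
\pi\big(\{(\gamma,\gamma'):d(\gamma(\tau_0),\gamma'(\tau_0))\ge\varrho\}\big)\le\eta(Z)\longrightarrow0\qquad\text{as }\eps\to0.
\]
It remains to let $\varrho$ and $\tau_0$ range over the rationals.
\end{proof}

To treat \eqref{transport}, we use Smirnov's decomposition \cite{S} in the following form, see \cite[Section 3]{BB}.

\begin{theorem}\label{smirnov}
Let $w\ge0$ have compact support in $\rr\times\rr^n$. Assume that $w$, $w\bb$ and $g=\partial_\tau w+\divv(w\bb)$ are integrable. Then there is a finite measure $\xi$ on integral curves $\gamma:[t_\gamma^-,t_\gamma^+]\to\rr^n$ of $\bb$ such that, for every bounded Borel function $\zeta$,
\[
\int w\zeta=\iint_{t_\gamma^-}^{t_\gamma^+}\zeta(\tau,\gamma(\tau))\,d\tau\,d\xi(\gamma),\qquad
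\int g\zeta=\int\Big[\zeta\big(t_\gamma^-,\gamma(t_\gamma^-)\big)-\zeta\big(t_\gamma^+,\gamma(t_\gamma^+)\big)\Big]d\xi(\gamma).
\]
\end{theorem}

In \eqref{transport}, the term $\langle\bb,\nabla u\rangle$ means $\divv(u\bb)-u\divv\bb$. A bounded solution is \emph{renormalized} if, for every $\Theta\in C^1(\rr)$, the function $\Theta(u)$ solves $\partial_\tau\Theta(u)+\langle\bb,\nabla\Theta(u)\rangle+cu\Theta'(u)=0$ with initial datum $\Theta(u_0)$.

\begin{theorem}\label{wellposed}
Let $\bb$ be a contact velocity of bounded deformation on a Carnot group. Assume that
\[
\divv\bb\in L^1(0,\bar\tau;L^\infty(\G)),\qquad\frac{|\bb|}{1+d(p,0)}\in L^1(0,\bar\tau;L^1(\G))+L^1(0,\bar\tau;L^\infty(\G)).
\]
Then $\bb$ has a unique regular Lagrangian flow $\Phi$. For every $u_0\in L^\infty(\G)$ and $c\in L^1(0,\bar\tau;L^\infty(\G))$, problem \eqref{transport} has a unique bounded distributional solution. This solution is renormalized, and it is given by
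\begin{equation}\label{formula}
u(\tau,\Phi(\tau,p))=u_0(p)\exp\Big(-\int_0^\tau c(t,\Phi(t,p))\,dt\Big).
\end{equation}
\end{theorem}
\begin{proof}
Set $L=\exp\int_0^{\bar\tau}\|\divv\bb_\tau\|_{L^\infty}\,d\tau$.

\emph{Step 1: the flow.} Let $\omega_i$ be standard mollifiers with shrinking supports, and set
\[
\bb_i(\tau,p)=\int\omega_i(q)\operatorname{Ad}_q\bb(\tau,p\cdot q)\,dq.
\]
This is an average of pull-backs of $\bb$ by right translations. Hence $\bb_i$ is smooth in space, $\|\divv\bb_i(\tau,\cdot)\|_{L^\infty}\le\|\divv\bb_\tau\|_{L^\infty}$, and $\bb_i\to\bb$ in $L^1(0,\bar\tau;L^1_{\rm loc})$. The growth condition holds uniformly in $i$, and $|\bb_i|/(1+d(p,0))\in L^1(0,\bar\tau;L^\infty)$ for each $i$.

The left-invariant Riemannian distance $d_0$ satisfies $1+d\le C(1+d_0)$. Therefore $\bb_i$ has a global flow $\Phi^i$, whose Jacobian lies between $L^{-1}$ and $L$. Moreover, $\sup_\tau\log(1+d_0(\Phi^i(\tau,p),0))$ is bounded in $L^1_{\rm loc}(dp)$, uniformly in $i$. So the trajectories which start from a given ball stay in a larger ball, except for a set of uniformly small measure.

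We apply Theorem \ref{main} to $\bb$ and to the trajectories of $\Phi^i$ and $\Phi^l$, as in the proof of Theorem \ref{quantitative}(i). It shows that $(\Phi^i_\tau)_i$ is locally Cauchy in measure for every $\tau$. Approximating $\bb$ in $L^1$ by continuous fields and using the compression bound, we can pass to the limit in the integral form of \eqref{flow}. This gives a regular Lagrangian flow $\Phi$, which is unique by Theorem \ref{uniqueness}. The same argument, run backwards in time, shows that the inverses of $\Phi^i_\tau$ converge. Hence $\Phi_\tau$ is a.e.\ invertible, and $L^{-1}\LL^n\le(\Phi_\tau)_\#\LL^n\le L\LL^n$.

\emph{Step 2: the trajectories are disjoint.} Fix a ball $\Omega$ and $\varrho\in(0,1]$. We apply Theorem \ref{main}, with $\tau_0=0$, to the trajectories which stay well inside $\Omega$. We do so along a sequence $\eps_i\to0$ for which the bounds \eqref{Zbound} are summable. By the Borel-Cantelli lemma, after removing a null set, two such trajectories which start $\varrho$ apart never meet. Using countably many $\Omega$ and $\varrho$, we find a Borel set $G_0$ of full measure on which \emph{every} $\Phi_\tau$ is injective.

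For $\tau<0$, set $\bb=0$, $c=0$ and $\Phi_\tau=\mathrm{id}$. The map $\Psi(\tau,p)=(\tau,\Phi(\tau,p))$ is Borel and injective on $(-\infty,\bar\tau)\times G_0$. Its image has full measure, and $\Psi$ has a Borel inverse there. By Step 1, there is a function $\mathcal J$, with values in $[L^{-1},L]$, such that $\Psi_\#(\mathcal J\LL^{1+n})=\LL^{1+n}$.

\emph{Step 3: the continuity equation along the flow.} Let $w$ be bounded and compactly supported in $(-\infty,\bar\tau)\times\G$, and assume that $g=\partial_\tau w+\divv(w\bb)$ is integrable. We claim that
\begin{equation}\label{alongflow}
\partial_\tau\big(\mathcal J\,w\circ\Psi\big)=\mathcal J\,g\circ\Psi.
\end{equation}
Adding a multiple of a smooth cutoff and using linearity, we may assume that $w\ge0$. Let $\xi$ be given by Theorem \ref{smirnov}.

Fix rationals $t_1<t_2$, and consider the curves with $t_\gamma^-<t_1<t_2<t_\gamma^+$. On $[t_1,t_2]$ they have compression at most $\|w\|_{L^\infty}$: this holds at a.e.\ time, and hence at every time by continuity. We pair each of these curves with the trajectory $\Phi(\cdot,p)$, $p\in G_0$, which passes through $\gamma(t_1)$ at time $t_1$. These trajectories also have bounded compression. By Theorem \ref{uniqueness}, the two curves agree on $[t_1,t_2]$ for $\xi$-a.e.\ $\gamma$.

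By Step 2, the point $p$ does not depend on $t_1$ and $t_2$. Thus $\xi$-a.e.\ curve equals $\Phi(\cdot,p_\gamma)$ on its whole closed interval, for some $p_\gamma\in G_0$. For every test function $\zeta$ we obtain
\[
\int g\,\zeta\circ\Psi^{-1}=\int\big[\zeta(t_\gamma^-,p_\gamma)-\zeta(t_\gamma^+,p_\gamma)\big]\,d\xi(\gamma)=-\int w\,(\partial_\tau\zeta)\circ\Psi^{-1},
\]
which is \eqref{alongflow}.

\emph{Step 4: conclusion.} Let $u$ be a bounded solution of \eqref{transport}, extended by $u_0$ to negative times. We apply \eqref{alongflow} to $w=\chi$ and to $w=\chi u$, where $\chi$ runs through a sequence of cutoffs equal to $1$ on larger and larger sets. Almost every trajectory is bounded. Hence, for a.e.\ $p$,
\[
\partial_\tau\mathcal J=\mathcal J\,(\divv\bb)\circ\Psi,\qquad\partial_\tau\big(\mathcal J\,u\circ\Psi\big)=\mathcal J\,\big((\divv\bb-c)u\big)\circ\Psi.
\]
These identities give \eqref{formula}, and hence uniqueness.

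Conversely, define $u$ by \eqref{formula}. The first identity above does not involve $u$, so it is still available. In the weak formulation for $\Theta(u)$, we change variables by $\Psi$ and use the chain rule in $\tau$ along each trajectory. This shows that $u$ is a renormalized solution. Taking $\Theta(u)=u$, we see that it solves \eqref{transport}.
\end{proof}

\end{document}
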